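# An all-or-nothing law for the directed landscape

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cut time into slabs of length $\epsilon$, and make an arbitrary observation of the directed landscape in each slab. We prove that if the observations miss a fixed fraction of the variance of the passage times across a slab, however small, then they become independent of the landscape as $\epsilon\to0$. It follows that every self-similar noise coupled to the landscape either determines it or is independent of it. In particular, the landscape has no nontrivial proper self-similar subnoise. We deduce a zero-one law for exponential last passage percolation, and show that knowing all the weights to any fixed number of digits gives no information about the scaling limit.

## 1. Introduction

### 1.1. Preface

The directed landscape of Dauvergne, Ortmann and Virág [DOV22] is the scaling limit of last passage percolation and of other models in the KPZ universality class. Each such model is a function of a field of independent random variables, and one would like to know which features of that field matter in the limit.

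Himwich and Parekh [HP24] gave a first answer. They showed that the landscape is a black noise in the sense of Tsirelson and Vershik [TV98], and deduced that it is independent of any Gaussian white noise with which it jointly forms a noise. Thus local averages of the weights are useless for predicting large-scale passage times. Averaging discards almost all of the environment, however. Their result leaves open what happens when almost nothing is discarded.

**Question 1.1.** Can another noise carry some, but not all, of the information in the directed landscape?

**Question 1.2.** If every weight of a last passage model is known to a hundred decimal places, what can be predicted about its scaling limit?

We show that the answer to the first question is no for self-similar noises, and that the answer to the second, for exponential weights, is nothing. Both follow from one principle: any fixed loss of information at small scales becomes a total loss at large scales.

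### 1.2. Background and Results

#### 1.2.1. Observations of the directed landscape

We write $(L\circ L')(x,z)=\sup_y\,[L(x,y)+L'(y,z)]$, and use the same notation when a factor is a function of one variable.

**Definition 1.3.** The directed landscape is the random continuous function $\mathcal L_{s,t}(x,y)$, $s<t$, with the following properties. It has independent increments over disjoint time intervals, it satisfies $\mathcal L_{s,t}\circ\mathcal L_{t,u}=\mathcal L_{s,u}$, and $q^{-1}\mathcal L_{s,s+q^3}(q^2\cdot,q^2\cdot)$ is an Airy sheet for all $s$ and $q>0$.

Its law is invariant under translations of space and time and under 1:2:3 scaling. Let $\mathcal F_{s,t}$ be the $\sigma$-field generated by the landscape between times $s$ and $t$.

**Definition 1.4.** An *observation of mesh* $\epsilon$ consists of times $t_k=t_0+k\epsilon$ and $\sigma$-fields $\mathcal O_k$, $k\in\mathbb Z$, such that the $\sigma$-fields $\mathcal O_k\vee\mathcal F_{t_k,t_{k+1}}$ are independent. We put $\mathcal O=\bigvee_k\mathcal O_k$. The *loss* of the observation in direction $y\in\mathbb R$ is
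$$\operatorname{loss}_y(\mathcal O)=\inf_{k,x}\ \epsilon^{-2/3}\,\mathbb E\operatorname{Var}\big(\mathcal L_{t_k,t_{k+1}}(x,x+\epsilon^{2/3}y)\,\big|\,\mathcal O_k\big).$$

The observation may be nonlinear, randomized and nonlocal in space, and it may vary from slab to slab. Here is our main theorem.

**Theorem 1.5.** *Let $F$ be a square integrable function of $\mathcal L$, let $y\in\mathbb R$, and let $\eta>0$. Then*
$$\lim_{\epsilon\to0}\ \sup\ \operatorname{Var}\big(\mathbb E[F\mid\mathcal O]\big)=0,$$
*where the supremum is over all observations of mesh $\epsilon$ with $\operatorname{loss}_y(\mathcal O)\ge\eta$.*

The black noise property corresponds to one particular observation. Reveal each slab with probability $1/2$, independently. If $F$ is $\mathcal F_{0,1}$-measurable and linear in the sense of [HP24], and the slabs partition $[0,1]$, then $\operatorname{Var}\mathbb E[F|\mathcal O]=\frac12\operatorname{Var}F$. Theorem 1.5 therefore forces $F=0$.

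#### 1.2.2. Noises coupled to the landscape

**Definition 1.6.** A *companion noise* is a family of $\sigma$-fields $\mathcal N_{s,t}$ such that $\mathcal N_{s,u}=\mathcal N_{s,t}\vee\mathcal N_{t,u}$, and such that the $\sigma$-fields $\mathcal N_{s,t}\vee\mathcal F_{s,t}$ are independent over disjoint open intervals. Put $\mathcal N=\bigvee_{s<t}\mathcal N_{s,t}$. The conditional law of $\mathcal L$ given $\mathcal N$ is a random measure. We call $\mathcal N$ *stationary* if the distribution of this measure is invariant under space-time translations, and *self-similar* if it is also invariant under 1:2:3 scaling.

**Theorem 1.7.** *For a stationary companion noise, exactly one of the following holds.*

1. *$\mathcal N$ is independent of $\mathcal L$.*
2. *For every $y$, we have $\epsilon^{-2/3}\,\mathbb E\operatorname{Var}(\mathcal L_{0,\epsilon}(0,\epsilon^{2/3}y)\mid\mathcal N)\to0$ as $\epsilon\to0$.*

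*If $\mathcal N$ is self-similar, then in the second case $\mathcal L$ is $\mathcal N$-measurable.*

**Corollary 1.8.** *A subnoise of the directed landscape that is invariant under translations and scaling is either trivial or the whole noise. If two directed landscapes jointly have independent increments, and are jointly invariant under translations and scaling, then either they are independent or each is a function of the other.*

#### 1.2.3. Last passage percolation

Let $(\omega_v,\theta_v)_{v\in\mathbb Z^2}$ be i.i.d. pairs, with $\omega_v$ exponential of mean one. We regard $\theta_v$ as what is known about $\omega_v$. Let $G(u,v)$ be the largest $\omega$-weight of an up-right path from $u$ to $v$, and let $G_n=G((0,0),(n,n))$. With $(x,s)_n=(\lfloor ns+2^{5/3}n^{2/3}x\rfloor,\lfloor ns\rfloor)$, the fields
$$\mathcal L^n_{s,t}(x,y)=\frac{G((x,s)_n,(y,t)_n)-4n(t-s)-2^{8/3}n^{2/3}(y-x)}{2^{4/3}n^{1/3}}$$
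converge in law to $\mathcal L$, uniformly on compact sets [DV21]. We interpolate them to be continuous. Put
$$\vartheta_n=\mathbb E\operatorname{Var}(G_n\mid\theta)\big/\operatorname{Var}G_n .$$

**Theorem 1.9.** *Either $\vartheta_n\to0$, or $\mathbb E[F(\mathcal L^n)\mid\theta]\to\mathbb EF(\mathcal L)$ in $L^2$ for every bounded continuous $F$. The second alternative holds if there is $c>0$ such that*
$$\mathbb E\operatorname{Var}(\phi(\omega_0)\mid\theta_0)\ge c\operatorname{Var}\phi(\omega_0)\tag{1.1}$$
*for all convex, nondecreasing, Lipschitz functions $\phi$.*

**Corollary 1.10.** *For every $\kappa>0$, the field $\mathcal L^n$ is asymptotically independent of the rounded weights $\theta_v=\lfloor\omega_v/\kappa\rfloor$. In particular, exponential last passage percolation and the geometric model obtained by rounding its weights converge jointly to two independent directed landscapes.*

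Earlier work in this direction concerns specific perturbations.

- Noise sensitivity under resampling goes back to [BKS99]; see [GPS10] for percolation.
- Chaos of geodesics under Gaussian perturbations was studied by Chatterjee [Cha14] and by Ganguly and Hammond [GH20].
- Ahlberg, Hillairet and Toropova [AHT26] proved noise sensitivity of the passage time in the geometric model.
- Bhatia [Bha26] obtained a nontrivial dynamics on the landscape.
- Ganguly, Ginsburg and Himwich [GGH26] studied temperature chaos, and proved the conjecture recorded in [HP24] that the landscape is a two-dimensional black noise. We use the factorization part of their theorem.

Noise sensitivity alone cannot give our results. For instance, a function of the rounded weights may be very sensitive to resampling, yet it is determined by $\theta$. What has to be shown is that the landscape depends on *every* part of its noise. Corollary 1.8 is an analogue of primeness in ergodic theory [Rud79].

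The proof has three ingredients.

1. *A pigeonhole argument over scales.* We use a version of Tsirelson's spectral sets [Tsi04] in which each slab is empty, seen or hidden. The first hidden slab and the last nonempty slab separate at only one scale. We show that if the observation predicts $F$, they must separate at every scale with probability bounded below.
2. *An estimate for two replicas.* As in [HP24], the influence of a slab is governed by the near-maximizers of a sum of Airy processes. For two paths with a common past and independent futures, we obtain a bound with no logarithmic loss from Brownian motion in a wedge.
3. *A sign argument.* Two thin slabs containing tall spikes force all nearby optimal paths through two points. Between the spikes, we arrange that one local change raises the passage time in the landscape and lowers it in a conditionally independent copy. Opposite signs exclude cancellation, so no description of the conditional law is needed.

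Our method gives no rate in Theorem 1.5, and it leaves the following question open.

**Question 1.11.** In Corollary 1.8, if the two landscapes determine each other, must they be equal? Which companion noises satisfy the second alternative of Theorem 1.7 without being self-similar?

### 1.3. Notation

The letters $C,c$ denote positive constants that may change from line to line, and $\|\cdot\|$ is the $L^2$ norm. Brownian motions have variance $2$ per unit length unless stated otherwise. A *sheet of duration* $t$ is a copy of $\mathcal L_{0,t}$. When a center $x$ is understood, we write
$$\lambda(y)=\log(e+|y-x|),\qquad d(y)=1+|y-x|.$$

### 1.4. Structure of the Paper

Section 2 reduces Theorem 1.5 to Proposition 2.1. Sections 3 and 4 contain the estimates on Airy sheets and on replicas. Proposition 2.1 is proved in Section 5, and the remaining results in Section 6.

## 2. Reducing the theorem to an estimate on neighboring slabs

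Call $F$ *regular* if
$$F=\Phi(X_1,\dots,X_m),\qquad X_i=\mathcal L_{s_i,u_i}(x_i,y_i),\qquad \Phi\in C^1,\quad 1\le\partial_i\Phi\le2 .$$
Every compactly supported $C^1$ function of $X_1,\dots,X_m$ is a multiple of a difference of two regular functions. So regular functions span a dense subspace of $L^2$, and it suffices to prove Theorem 1.5 for them.

Given an observation, we work with the product of the $\sigma$-fields $\mathcal O_k\vee\mathcal F_{t_k,t_{k+1}}$. Let $\mathsf P_k$ be the conditional expectation that retains only $\mathcal O_k$ from slab $k$. Let $\mathsf E_k$ be the one that retains nothing from slab $k$. Both retain all other slabs. Define
$$F_k=\prod_{j\le k-2}\mathsf P_j\prod_{j\ge k+3}\mathsf E_j\,F,\qquad J_k=\|(1-\mathsf P_k)(1-\mathsf E_{k+1})F_k\|^2 .$$

**Proposition 2.1.** *Let $F$ be regular, let $y_0\in\mathbb R$, and let $\eta,\zeta>0$. There are $c_*,\epsilon_*>0$ such that every observation of mesh at most $\epsilon_*$ with*
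$$\operatorname{loss}_{y_0}(\mathcal O)\ge\eta,\qquad\operatorname{Var}\mathbb E[F|\mathcal O]\ge\zeta$$
*satisfies $\sum_kJ_k\ge c_*$.*

*Proof of Theorem 1.5, assuming Proposition 2.1.* The projections $\mathsf E_k$, $\mathsf P_k-\mathsf E_k$ and $1-\mathsf P_k$ are orthogonal and sum to the identity. We say that they correspond to slab $k$ being *empty*, *seen* and *hidden*. Projections for different slabs commute, and a regular $F$ depends on finitely many slabs. The squared norms of the components of $F$ therefore define a measure $\mu$, of mass $\mathbb EF^2$, on assignments of these three states to the slabs.

Let $a$ be the first hidden slab, with $a=\infty$ if there is none, and let $b$ be the last nonempty slab. Then $\mu(a<\infty)=\mathbb E\operatorname{Var}(F|\mathcal O)$.

Merging the slabs in consecutive groups of $n$ gives an observation of mesh $n\epsilon$ with the same $\mathcal O$. A group is hidden when one of its members is hidden, and empty when all are empty. Let $J^{j,n}$ be the quantity $J$ attached to the group $\{j,\dots,j+n-1\}$. Then
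$$J^{j,n}\le\mu(j-n\le a<j+n\le b<j+3n).\tag{2.1}$$

**Step 1. The loss persists at larger scales.** Taking $n=1$ in (2.1) gives $\sum_kJ_k\le2\,\mathbb E\operatorname{Var}(F|\mathcal O)$. Apply Proposition 2.1 to $X=\mathcal L_{0,1}(0,0)$ with $\zeta=\frac12\operatorname{Var}X$. Every observation of mesh at most $\epsilon_*$ and loss at least $\eta$ then satisfies
$$\mathbb E\operatorname{Var}(X|\mathcal O)\ge\eta':=\tfrac12\min(\operatorname{Var}X,\,c_*).$$
The hypothesis on the loss is preserved by translation and scaling. Hence, for $n\ge n_0:=\lceil1/\epsilon_*\rceil$, every merging into groups of $n$ has loss at least $\eta'$ in direction $0$.

**Step 2. Summing over scales.** Let $F$ be regular, and suppose that $\operatorname{Var}\mathbb E[F|\mathcal O]\ge\zeta$. Let $c_*',\epsilon_*'$ be the constants of Proposition 2.1 for $F,0,\eta',\zeta$. If $n_0\le n\le\epsilon_*'/\epsilon$, the proposition applies to each of the $n$ possible groupings. Averaging over them and using (2.1),
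$$c_*'\le\frac1n\sum_{j\in\mathbb Z}J^{j,n}\le\int\frac{b-a}{n}\,\mathbf 1_{\{0<b-a<4n\}}\,d\mu .$$
The sum of the right side over all powers of two $n$ is at most $8\,\mathbb EF^2$. Thus the number of powers of two between $n_0$ and $\epsilon_*'/\epsilon$ is bounded, uniformly over the observations considered. This is impossible for small $\epsilon$. ∎

## 3. Local resampling and two configurations of Airy sheets

We use the following known facts.

**(L1)** Each of $\mathcal L_{0,1}(0,\cdot)$ and $\mathcal L_{0,1}(\cdot,0)$ has the law of the top line $\mathcal P$ of the parabolic Airy line ensemble.

- The process $\mathcal P(y)+y^2$ is stationary and ergodic [CS14].
- For $s\ge1$, we have $\mathbb P(\mathcal P(0)\ge s)\ge e^{-Cs^{3/2}}$ [TW94].
- Given the lower lines and the values of $\mathcal P$ outside an interval, $\mathcal P$ is a Brownian bridge on that interval conditioned to stay above the second line [CH14].
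- On each interval $[0,R]$, the law of $\mathcal P-\mathcal P(0)$ has a bounded density with respect to Brownian motion [Dau24].

**(L2)** There is a random $\mathfrak C$ with $\mathbb P(\mathfrak C>s)\le Ce^{-cs^{3/2}}$ such that, for all $y,z$,
$$|\mathcal L_{0,1}(y,z)+(y-z)^2|\le\mathfrak C+C\log^{2/3}(2+|y|+|z|).$$
This is [DSV22, Lemma 5.3].

**(L3)** Geodesics exist and are ordered. A geodesic of duration one between fixed endpoints stays within distance $s$ of the segment joining them, except with probability $Ce^{-cs^3}$ [DOV22].

**(L4)** Attach to each space-time rectangle the $\sigma$-field recording the maximal lengths of paths that stay inside it. If a rectangle is cut into smaller rectangles, their $\sigma$-fields are independent and generate that of the original [GGH26, Section 7].

By (L4), we may resample the noise in a union of rectangles, and the result is again a directed landscape.

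**Lemma 3.1.** *Let $L,L'$ be the sheets over $[0,t]$, $1\le t\le4$, before and after resampling in a union of rectangles. Suppose these rectangles have spatial distance at least $s$ from an interval or half-line $I$. Then $L=L'$ on $I^2$, except with probability $Ce^{-cs^3}$.*

*Proof.* For each endpoint $y$ of $I$, consider the geodesics from $(y,0)$ to $(y,t)$ in both landscapes. By (L3) they all stay within $s/2$ of their starting points, except with the stated probability. By ordering, in both landscapes every pair of points of $I$ is then joined by a geodesic in the $s/2$-neighborhood of $I$. Maximal lengths in this strip are unchanged by the resampling. ∎

For two sheets $L,L'$ of duration $t\in[1,4]$, let $Z_x(L,L')$ be the least $Z\ge1$ with the following two properties:

- both sheets differ from $-(y-z)^2/t$ by at most $Z(\lambda(y)+\lambda(z))$ at every $(y,z)$;
- $L=L'$ on $(x+Z,\infty)^2\cup(-\infty,x-Z)^2$.

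If the resampling takes place within distance $\rho$ of $x$, then (L2) and Lemma 3.1 give
$$\mathbb P(Z_x>\rho+s)\le Ce^{-cs}.\tag{3.1}$$

In the next two lemmas the center is $x=0$.

**Lemma 3.2 (Spikes).** *Fix $\sigma\in(0,1)$. Let $a$ be large, and let $A$ be a sheet of duration $\tau=a^{-10}$. With probability at least $e^{-a^7}$,*
$$A(0,0)\ge a,\qquad A(y,z)\le\lambda(y)+\lambda(z)-(y-z)^2\quad\text{for }(y,z)\notin[-\sigma,\sigma]^2.\tag{3.2}$$

*Proof.* By (L1) and scaling, $p:=\mathbb P(A(0,0)\ge a)\ge e^{-Ca^{13/2}}$. By (L2) and scaling, for large $a$,
$$A(y,z)\le-(y-z)^2/\tau+\tau^{1/3}\mathfrak C+\tfrac12(\lambda(y)+\lambda(z)).\tag{3.3}$$
The event $\tau^{1/3}\mathfrak C>a^2$ has probability at most $Ce^{-ca^8}=o(p)$. Outside it, the upper bound in (3.2) holds whenever $|y-z|\ge\sigma/2$. The remaining pairs lie in one of the quadrants $\{y,z>\sigma/2\}$ and $\{y,z<-\sigma/2\}$.

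Let $A'$ be obtained by resampling in the strip $|y|<\sigma/4$. Let $A''$ be obtained by independently resampling outside this strip. Then $A'$ and $A''$ are independent. By Lemma 3.1 and scaling, $A=A'$ on the two quadrants and $A(0,0)=A''(0,0)$, except with probability $Ce^{-c\sigma^3/\tau^2}=o(p)$.

By (3.3), with probability at least $1/2$ the sheet $A'$ satisfies the upper bound in (3.2) everywhere. So (3.2) has probability at least $p/2-o(p)$. ∎

**Lemma 3.3 (Opposite signs).** *For $\eta>0$ and $y_0\in\mathbb R$, there are $\sigma,\eta_1,p_0\in(0,1)$ with the following property. Let $(B^1,B^2)$ be any coupling of two Airy sheets with*
$$\mathbb E(B^1(0,y_0)-B^2(0,y_0))^2\ge\eta.$$
*Let $D^1,D^2$ be independent Airy sheets, independent of this pair. With probability at least $p_0$,*
$$B^1\circ D^1\ge B^1\circ D^2+\eta_1\quad\text{and}\quad B^2\circ D^1\le B^2\circ D^2\qquad\text{on }[-\sigma,\sigma]^2.\tag{3.4}$$

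*Proof.* We first show that, for any such coupling, with positive probability
$$(B^1\circ D^1)(0,0)>(B^1\circ D^2)(0,0),\qquad(B^2\circ D^1)(0,0)<(B^2\circ D^2)(0,0).\tag{3.5}$$

Put $b_j=B^j(0,\cdot)$. By ergodicity, $R^{-1}\int_0^R(b_1-b_2)\to0$ almost surely. Also $b_1(y_0)\ne b_2(y_0)$ with positive probability. Hence $b_1-b_2$ is nonconstant with positive probability. Condition on such a pair, and choose points $z_1,z_2$ at which $b_1-b_2$ takes values $d_1>d_2$.

Let $0<\delta<\min(1/2,(d_1-d_2)/8)$. Choose an interval $I_l$ around $z_l$ on which $|b_1-b_2-d_l|\le\delta$, and put $f_l=D^l(\cdot,0)$. For large $H$, with positive probability,
$$\max(b_1+f_l)<H-1,\qquad\max(b_2+f_l)<H-d_l-1 .$$
Resample $f_l$ on $I_l$ using the Gibbs property. With positive probability, the result is uniformly within $\delta$ of $f_l+\varphi$, for any prescribed continuous $\varphi\ge0$ vanishing at the ends of $I_l$. Therefore, for any $H_l\ge H$, with positive probability
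$$|\max(b_1+f_l)-H_l|\le\delta,\qquad|\max(b_2+f_l)-(H_l-d_l)|\le2\delta .$$
Taking $H_1=H+(d_1-d_2)/2$ and $H_2=H$ gives (3.5).

If the lemma were false, there would be couplings for which (3.4), with $\sigma=\eta_1=1/n$, has probability less than $1/n$. Pass to a weak limit. By (L2), the second moment condition survives and the four compositions converge jointly to the compositions of the limits.

For each $k$, consider the event that both inequalities in (3.5) hold on $[-1/k,1/k]^2$ with margin greater than $1/k$. It is open, and it is contained in (3.4) once $n\ge k$. So it has probability zero in the limit. The union of these events is (3.5), which is a contradiction. ∎

## 4. Estimates on two replicas

We begin with a wedge estimate. Its exponent is due to Spitzer [Spi58], and it is the two-pursuer case of the capture problem of Bramson and Griffeath [BG91]. We need a version with a drift and a moving boundary.

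**Lemma 4.1.** *Let $U^1,U^2$ be Brownian motions from $0$, with variances $4$ and covariance $2$ per unit time. For $1\le a\le\sqrt t$ and $\nu\in\mathbb R$,*
$$\mathbb P\big(U^l(y)+\nu y/\sqrt t\le a+(1+y)^{1/4}\ \text{ for }0\le y\le t,\ l=1,2\big)\le Ca^{3/2}t^{-3/4}\psi(\nu),$$
*where $\psi(\nu)=e^{-c\nu^2}$ for $\nu\ge0$ and $\psi(\nu)=(1+|\nu|)^{3/2}$ for $\nu<0$.*

*Proof.* Suppose first that $\nu\ge-1$. After a linear change of coordinates, the event says that a standard planar Brownian motion $Y$ with drift $f(y)\mathbf e$ stays in a wedge of opening $2\pi/3$ until time $t$. Here $\mathbf e$ is a fixed vector on the bisector, the starting point is $z_0=(a+1)\mathbf e$, and
$$f(y)=\tfrac14(1+y)^{-3/4}-\nu/\sqrt t.$$

Let $u$ be the positive harmonic function of the wedge, which is homogeneous of degree $3/2$. Let $Q$ be the Doob transform by $u$ of the driftless motion. By Girsanov's theorem, the probability equals
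$$u(z_0)\,\mathbb E^Q\big[\mathcal Z/u(Y_t)\big],\qquad\log\mathcal Z=\int_0^tf\,\mathbf e\cdot dY-\frac{|\mathbf e|^2}2\int_0^tf^2 .$$

For $|z_0|\le C\sqrt t$, the series for the killed heat kernel [BS97] bounds that kernel by $Ct^{-5/2}u(z_0)u(z)e^{-c|z|^2/t}$. Hence $\mathbb E^Qu(Y_t)^{-2}\le Ct^{-3/2}$.

Under $Q$, the process $|Y|$ is a Bessel process of dimension five. It can therefore be coupled with a standard five-dimensional Brownian motion $W$ from $0$ so that
$$\mathbf e\cdot(Y_y-z_0)\le|\mathbf e|(|Y_y|-|z_0|)\le|\mathbf e||W_y| .$$
We also have $\int_0^tf^2\ge\nu^2/2-C$. When $\nu\ge0$, the inequality $\mathbf e\cdot Y_t\ge0$ gives $-\nu t^{-1/2}\mathbf e\cdot(Y_t-z_0)\le C\nu$. Integration by parts now yields
$$\log\mathcal Z\le C-c\nu^2+Ct^{-1/2}|W_t|+C\int_0^\infty(1+y)^{-7/4}|W_y|\,dy .$$
The last two terms have Gaussian tails, uniformly in $t$. The claim follows from Cauchy–Schwarz and $u(z_0)\le Ca^{3/2}$.

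If $\nu<-1$, apply the case $\nu=-1$ up to time $t/\nu^2$. If $a^2>t/\nu^2$, the bound is trivial. ∎

Fix $\kappa>0$ and $x_*,y_*\in\mathbb R$. For large $T$, let $h$ and $g$ be independent, with the laws of
$$h(y)=\sqrt T\,\mathcal L_{0,t_1}(x_*,y/T),\qquad g(z)=\sqrt T\,\mathcal L_{0,t_2}(z/T,y_*),\qquad t_1,t_2\in[\kappa,1/\kappa].$$
All bounds below are uniform in $t_1,t_2$. Put $V=h+g$, $N=T\log T$ and $\varsigma=1/100$. For integers $|x|\le N/2$, define
$$\alpha_x=\sup_{|y|\le N}\frac{V(y)-V(x)}{d(y)^\varsigma},\qquad\gamma_x=\sup_{|y|\le N}\big(V(y)-V(x)+d(y)^\varsigma\big),$$
$$\beta_x=1\vee\max_{j\in\mathbb Z,\,|j|\le N+1}\frac{\operatorname{osc}_{[j,j+1]}h+\operatorname{osc}_{[j,j+1]}g}{\lambda(j)} .$$
Both $\alpha_x$ and $\gamma_x$ measure how far $x$ is from maximizing $V$. A bound on $\alpha_x$ allows distant points to be somewhat higher than $x$, whereas a bound on $\gamma_x$ requires them to be lower.

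Summing over unit intervals and using Young's inequality, we get for $f\in\{h,g\}$ and $y,z\in[-N,N]$,
$$|f(y)-f(z)|\le C\beta_x^3\lambda(y)^3+(y-z)^2/100.\tag{4.1}$$

For random variables $(Y_x)_{|x|\le N/2}$, put
$$\|Y_x\|_*^2=T^{1/2}\sum_x\mathbb EY_x^2.$$
An event is *negligible* if its probability is $O(T^{-k})$ for every $k$.

**Proposition 4.2.**

*(a) For $R,S\ge1$, we have $\big\|\mathbb P(\alpha_x\le R,\ \beta_x\ge S\mid h)\big\|_*\le CR^Ce^{-cS}$.*

*(b) For $R\ge1$ and $\delta>0$, there is $S$ such that $\big\|\mathbb P(\alpha_x\le R,\ \gamma_x>S\mid h)\big\|_*\le\delta$ for all large $T$.*

*Proof.* Let $g'$ be an independent copy of $g$. The second moment of $\mathbb P(E\mid h)$ is the probability that $E$ occurs for both replicas $(h,g)$ and $(h,g')$.

By (L1), the increments of $h,g,g'$ on $[x-T,x+T]$ have a bounded density with respect to independent Brownian motions with drifts. The two sums $h+g$ and $h+g'$ then have the same drift $m$, which satisfies
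$$c|x|/T-C\le\sqrt T|m|\le C(1+|x|/T).$$
We use this comparison for all events in that window. It also shows that the oscillation over any unit interval in $[-2N,2N]$ has a Gaussian tail.

For $0\le r\le T/2$, let $w_r$ be the total oscillation of the three paths on $[x-r,x+r]$. If $\alpha_x\le R$, then for $0\le y\le T-r$,
$$V(x+r+y)-V(x+r)\le a_r+(1+y)^{1/4},\qquad a_r=w_r+R^2+r^{2\varsigma}.$$
Suppose $a_r\le\sqrt{T/2}$. Given the paths up to $x+r$, Lemma 4.1 bounds the probability of these inequalities for both replicas by
$$Ca_r^{3/2}\,T^{-3/4}\,\psi(m\sqrt{T-r}).\tag{4.2}$$
The same bound holds on the left, with $-m$ in place of $m$. The product of the two factors $\psi$ is at most $Ce^{-c(x/T)^2}$, whose sum over $x$ is at most $CT$.

**Proof of (a).** For $S>1$, let $G_j$ be the event that the $j$th ratio in the definition of $\beta_x$ is at least $S$. Then $\mathbb P(G_j)\le Ce^{-cS^2\lambda(j)^2}$. For $S=1$, use instead the single sure event, with $j=x$.

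If $R>T^{0.1}$, a union bound over $j$ already proves (a). Otherwise put $r=|j-x|+1$. The terms with $r>T^{0.1}$ contribute at most $CT^{-10}e^{-cS}$. By Cauchy–Schwarz, so do the remaining terms on the event $w_r>T^{0.4}$.

On what is left, apply (4.2) on both sides. The probability for two replicas is at most
$$CT^{-3/2}e^{-c(x/T)^2}\sum_j\mathbb E[a_r^3\mathbf 1_{G_j}]\le CR^6e^{-cS}\,T^{-3/2}e^{-c(x/T)^2}.$$
Summing over $x$ proves (a).

**Proof of (b).** We discard the negligible event that one of the three paths oscillates by more than $T^{0.499}$ on an interval of length $4T^{0.99}$ in $[-2N,2N]$. If $\alpha_x\le R$ and $\gamma_x>S$, there is $y\in[-N,N]$ with
$$d(y)^\varsigma\ge S/(R+1),\qquad V(y)-V(x)\ge-d(y)^\varsigma .$$

*Case 1: $r\le|y-x|\le2r$ for a power of two $r\le T^{0.99}$.* Say $y>x$. Note that $r$ is large when $S$ is large. We have
$$\Big|\max_{[x+r,x+2r]}V-V(x)\Big|\le R(3r)^\varsigma.\tag{4.3}$$
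We bound the probability for two replicas on four successive regions.

- By (4.2) with $r=0$, the interval $[x-T,x]$ contributes $C_RT^{-3/4}\psi(-m\sqrt T)$.
- By Lemma 4.1, the interval $[x,x+r/2]$ contributes $C_Rr^{-3/4}$.
- Given the preceding paths, (4.3) has probability at most $C_Rr^{\varsigma-1/2}$. Indeed, the quantity inside the absolute value contains the independent Gaussian increment over $[x+r/2,x+r]$ as a summand.
- If the oscillation on $[x,x+2r]$ is at most $r^{0.505}$, then (4.2) bounds the contribution of $[x+2r,x+T]$ by $C_Rr^{0.76}T^{-3/4}\psi(m\sqrt{T-2r})$.

For the last region, (4.2) needs only the oscillation to the right of $x$. Larger oscillations have a stretched exponential tail in $r$, so (4.2) shows that their contribution is of smaller order.

The total is at most $C_Rr^{-0.4}T^{-3/2}e^{-c(x/T)^2}$. After summing over $x$ and $r$, the contribution to $\|\cdot\|_*^2$ tends to zero as $S\to\infty$, uniformly in $T$.

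*Case 2: $|y-x|>T^{0.99}$.* Partition $[-N,N]$ into intervals with lengths between $T^{0.99}/8$ and $T^{0.99}/4$. The interval $I$ containing $y$ satisfies
$$\Big|\max_IV-V(x)\Big|\le T^{0.011}.\tag{4.4}$$
Let $\chi$ be the trapezoid that equals $1$ on $I$ and vanishes outside the concentric interval of triple length. Write $g=\xi\chi+g^\perp$, where $\xi=\int\chi'\,dg\big/\int\chi'^2$.

By the Gibbs property, given $g^\perp$ and the lower lines, $\xi$ is a centered Gaussian of variance $|I|$ conditioned to exceed some threshold. Its density at $s$ is therefore at most $C|I|^{-1/2}(1+|s||I|^{-1/2})$. On the event we retained, $|\xi|\le T^{0.499}$, so this is at most $CT^{-0.491}$.

The quantity inside the absolute value in (4.4) is $\xi$ plus a function of $(h,g^\perp)$. Let $E_x$ be the event that $V(z)-V(x)\le Rd(z)^\varsigma$ for $|z-x|\le T^{0.98}$. It is determined by $(h,g^\perp)$. After a union bound over $I$, the probability of Case 2 given $h$ is at most $T^{-0.45}\,\mathbb P(E_x\mid h)$.

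Lemma 4.1 gives $\mathbb E[\mathbb P(E_x\mid h)^2]\le C_RT^{-1.47}$. The contribution to $\|\cdot\|_*^2$ is thus at most $C_RT^{1/2}NT^{-0.9}T^{-1.47}$, which tends to zero. ∎

## 5. Proof of the main result: Proposition 2.1

Fix $F,y_0,\eta,\zeta$, and an observation satisfying the hypotheses. Constants may depend on these four parameters, but not on the observation. We have
$$\operatorname{Var}\mathbb E[F|\mathcal O]=\sum_k\|\Delta_k\|^2,\qquad\Delta_k=(\mathsf P_k-\mathsf E_k)\prod_{j<k}\mathsf P_j\prod_{j>k}\mathsf E_j\,F .$$

The variable $\Delta_k$ is a projection of the increment over slab $k$ of the martingale $\mathbb E[F|\mathcal F_{-\infty,t}]$. This martingale is continuous in $L^2$. Indeed, by continuity of the landscape and localization of maximizers [DOV22, Corollary 10.7],
$$\mathcal L_{s,u}=\lim_{r\downarrow0}\mathcal L_{s,t-r}\circ\mathcal L_{t+r,u}\qquad(s<t<u).$$
So the $\sigma$-fields of the landscape outside $(t-r,t+r)$ increase to the full $\sigma$-field as $r\downarrow0$.

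Call a slab *interior* if it meets some $[s_i,u_i]$ and has distance at least $2\kappa$ from all the times $s_i,u_i$. By the preceding paragraph, we can fix a small $\kappa$ such that, for small $\epsilon$,
$$\sum_{k\text{ interior}}\|\Delta_k\|^2\ge\zeta/2.\tag{5.1}$$
There are at most $C/\epsilon$ interior slabs.

Fix an interior slab $k$ and a number $\tau\in(0,1)$. Rescale the landscape so that this slab becomes $[0,1]$, and put $T=\epsilon^{-2/3}$. Let $A^-,B,D,A^+$ be the sheets over
$$[-\tau,0],\qquad[0,1],\qquad[1,2],\qquad[2,2+\tau],$$
and put $L=A^-\circ B\circ D\circ A^+$.

Each $X_i$ either does not depend on this time interval or has the form
$$X_i=\epsilon^{1/3}\,h_i\circ L\circ g_i,$$
with $h_i,g_i$ as in Section 4. Sums over $i$ will refer to indices of the second kind. We write $\alpha^i_x,\beta^i_x,\gamma^i_x$ for the associated variables.

Let $\mathcal H$ be generated by the $\mathcal O_j$ with $j\le k-2$ and by the landscape on $[-1,-\tau]$. Let $\Xi$ be the conditional expectation of $F$ given $\mathcal H$ and the landscape on $[-\tau,2+\tau]$.

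The variable $\Delta_k$ is a projection of $\Xi-\mathbb E[\Xi|\mathcal H]$. Moreover, $\Xi$ is obtained from $F_k$ by a projection acting only on slab $k+2$. Therefore
$$\|\Delta_k\|^2\le\mathbb E\operatorname{Var}(\Xi|\mathcal H),\qquad J_k\ge\|(1-\mathsf P_k)(1-\mathsf E_{k+1})\Xi\|^2.\tag{5.2}$$

By (L3), the geodesics of the $X_i$ stay in $[-N/4,N/4]$ during $[-\tau,2+\tau]$ outside a negligible event. The same holds in every resampled landscape below. Since the $X_i$ have all moments, we may discard these events and restrict all maximizations to $[-N,N]$.

The $g_i$ are independent of the past. By Jensen's inequality, Proposition 4.2 remains true when we condition on $\mathcal H$ instead of $h_i$.

**Lemma 5.1.** *Let $K\ge\beta_x+Z_x(L,L')$. Then*
$$|h\circ L\circ g-h\circ L'\circ g|\le\Gamma_x:=C_0K^3\,\mathbf 1_{\{\alpha_x\le C_0K^3\}}$$
*for an absolute constant $C_0$.*

*Proof.* Suppose that $h\circ L\circ g>h\circ L'\circ g$. The maximizing pair $(y,z)$ for $L$ has $L(y,z)\ne L'(y,z)$. Hence $|y-x|,|z-x|\le K+r$, where $r=|y-z|$. By (4.1),
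$$h\circ L\circ g\le V(x)+CK^3+\frac{(K+r)^2}{50}-\frac{r^2}4+2K\log(e+K+r)\le V(x)+CK^3.$$
On the other hand, both values are at least $V(y')-2K\lambda(y')$ for every $y'$. This bounds $\alpha_x$. Taking $y'=x$ bounds the difference of the two values. The other case is symmetric. ∎

We will use the following consequence twice. Take $K=\beta_x+Z_x$, where $Z_x$ is independent of $(\mathcal H,h,g)$ and satisfies $\mathbb P(Z_x>s)\le Ce^{-cs}$ for $s\ge K_0/4$. If $K\in(2^j,2^{j+1}]$, then $\beta_x$ or $Z_x$ exceeds $2^{j-1}$. Proposition 4.2(a) and Minkowski's inequality give
$$\big\|\mathbb E[\Gamma_x\mathbf 1_{\{K>K_0\}}\mid\mathcal H,Z_x]\big\|_*\le\sum_{2^{j+1}>K_0}C2^{Cj}e^{-c2^j}\le Ce^{-cK_0}.\tag{5.3}$$

For $S\ge1$, define
$$w_x=\sum_i\mathbb P(\beta^i_x\le S,\ \gamma^i_x\le S\mid\mathcal H).$$
The next two lemmas compare both sides of Proposition 2.1 with this quantity.

**Lemma 5.2 (Upper bound).** *For every $\delta>0$, there are $S$ and $C_\delta$, not depending on $\tau$, such that for small $\epsilon$,*
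$$\|\Delta_k\|^2\le\epsilon\big(C_\delta\|w_x\|_*^2+\delta\big).$$

*Proof.* Apply the Efron–Stein inequality to $\Xi$, conditionally on $\mathcal H$. As independent variables, use the noise in each rectangle $[x,x+1]\times[-\tau,2+\tau]$ with $|x|\le N/2$, and the remaining noise in this time interval. By Lemma 3.1, the last variable makes a negligible contribution.

By Lemma 5.1, resampling the $x$th rectangle changes $\Xi$ by at most $2\epsilon^{1/3}\sum_i\mathbb E[\Gamma^i_x\mid\mathcal H,Z_x]$. Here $Z_x$ is as in (3.1) and $K=\beta^i_x+Z_x$. Since $\epsilon^{2/3}T^{-1/2}=\epsilon$, (5.2) gives
$$\|\Delta_k\|^2\le C\epsilon\Big\|\sum_i\mathbb E[\Gamma^i_x\mid\mathcal H,Z_x]\Big\|_*^2+o(\epsilon).$$

By (5.3), we can choose $K_0$ so that the part with $K>K_0$ has arbitrarily small norm. The other part is at most
$$C_0K_0^3\sum_i\mathbb P(\alpha^i_x\le C_0K_0^3,\ \beta^i_x\le K_0\mid\mathcal H).$$
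By Proposition 4.2(b), we can then choose $S\ge K_0$ so that the events $\gamma^i_x>S$ contribute an arbitrarily small norm. What remains is at most $C_0K_0^3w_x$. ∎

**Lemma 5.3 (Lower bound).** *For every $S\ge1$ and $\delta'>0$, there are $\tau\in(0,1)$ and $c'>0$ such that for small $\epsilon$,*
$$J_k\ge c'\epsilon\big(\|w_x\|_*^2-\delta'\big).$$

*Proof.* Let $\sigma,\eta_1,p_0$ be given by Lemma 3.3. Let $\rho\ge S$ be a large integer, and put $a=\rho^5$ and $\tau=a^{-10}$.

**Step 1. Reduction to local differences.** Let $B^1=B$, and let $B^2$ be a conditionally independent copy of $B$ given $\mathcal O_k$. By the assumption on the loss, this pair satisfies the hypothesis of Lemma 3.3 at every center $x$.

Let $Y$ be the difference between the values of $\Xi$ computed with $B^1$ and with $B^2$. By (5.2), $J_k$ is at least half the expected variance of $Y$ with respect to the noise in the time interval $[1,2]$.

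Take three independent copies of that noise, indexed by $0,1,2$. For $l=1,2$, let $D^l$ be the sheet built from copy $l$. For a center $x$, let $\hat D^l$ use copy $l$ in $[x-\rho,x+\rho]$ and copy $0$ outside. Put
$$M^{jl}=B^j\circ\hat D^l,\qquad L^{jl}=A^-\circ M^{jl}\circ A^+ .$$
Let $F^{jl}$ be the value of $F$ with $L^{jl}$ in place of $L$, and define
$$\mathcal M_x=F^{11}-F^{12}-F^{21}+F^{22}.$$

Let $\mathcal E_x$ be the event that, with center $x$, both $A^-$ and $A^+$ satisfy (3.2), and (3.4) holds. This event does not involve copy $0$. It is independent of $\mathcal H$ and of all the $h_i,g_i$, and
$$\mathbb P(\mathcal E_x)\ge p_0e^{-2a^7}.$$

Apply Bessel's inequality to the disjoint windows $[x-\rho,x+\rho]$ with $x$ in one residue class modulo $2\rho$, and then average over the classes. The variance of the projection of $Y$ onto one window is half the second moment of $\mathcal M_x$ after averaging out copy $0$, the future, and the past given $\mathcal H$. By Jensen's inequality,
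$$J_k\ge\frac1{8\rho}\sum_x\big\|\mathbb E[\mathcal M_x\mathbf 1_{\mathcal E_x}\mid\mathcal H]\big\|^2\ge c_\rho\,\epsilon\,\big\|\epsilon^{-1/3}\,\mathbb E[\mathcal M_x\mid\mathcal H,\mathcal E_x]\big\|_*^2.\tag{5.4}$$
Here conditioning on $\mathcal E_x$ means conditioning on its occurrence.

**Step 2. The signs.** Let $G_x$ be the event that both of the following hold:

- $Z_x(M^{j1},M^{j2})\le2\rho$ for $j=1,2$;
- $M^{jl}=B^j\circ D^l$ on $[x-\sigma,x+\sigma]^2$ for all $j,l$.

This event is independent of $A^\pm$. By Lemma 3.1 and (3.1),
$$\mathbb P(G_x^c\mid\mathcal E_x)\le Ce^{-c\rho}/p_0.\tag{5.5}$$

Put $\delta^j_i=h_i\circ L^{j1}\circ g_i-h_i\circ L^{j2}\circ g_i$. We claim that on $\mathcal E_x\cap G_x$,
$$\beta^i_x\le\rho\ \Longrightarrow\ \delta^1_i\ge0\ge\delta^2_i,\qquad\qquad\beta^i_x,\gamma^i_x\le S\ \Longrightarrow\ \delta^1_i\ge\eta_1.\tag{5.6}$$

To prove this, translate $x$ to $0$, drop the index $i$, and assume $\beta_x\le\rho$. Put $\tilde h=h\circ A^-$ and $\tilde g=A^+\circ g$, and let $H^-,H^+$ be their maxima on $[-\sigma,\sigma]$. By (3.2) and (4.1),
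$$H^-\ge h(0)+a,\qquad\tilde h(p)\le h(p)+C\rho^3\lambda(p)^3\quad\text{for }|p|>\sigma,\tag{5.7}$$
and likewise for $\tilde g$.

We maximize $\tilde h(p)+M^{jl}(p,q)+\tilde g(q)$ over three regions: the square $[-\sigma,\sigma]^2$, the outer region $(2\rho,\infty)^2\cup(-\infty,-2\rho)^2$, and the rest. The maximum over the square is at least $H^-+H^+-C\rho$.

In the third region, $|p|,|q|\le2\rho+r$ with $r=|p-q|$, and at least one of $|p|,|q|$ exceeds $\sigma$. By (5.7) and (4.1), the value there is at most
$$H^-+H^+-a+C\rho^3\log^3(e+2\rho+r)+\frac{(2\rho+r)^2}{50}-\frac{r^2}2\le H^-+H^+-a+C\rho^4 .$$
Since $a=\rho^5$, this region never contains a maximizer when $\rho$ is large.

The maximum over the outer region does not depend on $l$. By (3.4), the maximum over the square is larger for $(j,l)=(1,1)$ than for $(1,2)$ by at least $\eta_1$. It is no larger for $(2,1)$ than for $(2,2)$. This proves the first implication in (5.6).

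If also $\gamma_x\le S$, then (5.7) and (4.1) bound the value at any point of the outer region by
$$V(p)+C\rho^3\lambda(p)^3+C\rho^4\le V(0)+S-d(p)^\varsigma+C\rho^3\lambda(p)^3+C\rho^4\le V(0)+C\rho^4.$$
The square gives at least $V(0)+2a-C\rho$, so it contains the maximizer for every $j,l$. This proves the second implication.

**Step 3. The exceptional configurations.** By the mean value theorem,
$$\epsilon^{-1/3}\mathcal M_x=\sum_i(c_i\delta^1_i-c_i'\delta^2_i),\qquad c_i,c_i'\in[1,2].$$
Use (5.6) where it applies. Elsewhere use Lemma 5.1, with $Z_x=\max_jZ_x(L^{j1},L^{j2})$ and $K=\beta^i_x+Z_x$. For large $\rho$, (5.5) then gives
$$\epsilon^{-1/3}\,\mathbb E[\mathcal M_x\mid\mathcal H,\mathcal E_x]\ge\frac{\eta_1}2w_x-e_x,$$
where
$$e_x=4\sum_i\mathbb E\big[\Gamma^i_x\big(\mathbf 1_{\{\beta^i_x>\rho\}}+\mathbf 1_{G_x^c}\big)\,\big|\,\mathcal H,\mathcal E_x\big].$$

Under the conditioning on $\mathcal E_x$, the pair $(Z_x,G_x)$ remains independent of $(\mathcal H,h_i,g_i)$. Put $K_0=\rho^{36}$. Since $a^7=\rho^{35}$, (3.1) implies
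$$\mathbb P(Z_x>s\mid\mathcal E_x)\le Ce^{-cs}\qquad\text{for }s\ge K_0/4.$$
So (5.3) bounds the part of $e_x$ with $K>K_0$. On $K\le K_0$ we use Proposition 4.2(a) with $R=C_0K_0^3$, together with (5.5). Altogether,
$$\|e_x\|_*\le C\rho^Ce^{-c\rho}.$$

The squared norm on the right of (5.4) is therefore at least $\frac18\eta_1^2\|w_x\|_*^2-C\rho^Ce^{-c\rho}$. Fixing $\rho$ large enough completes the proof. ∎

*Proof of Proposition 2.1.* Choose $\delta$ so that the error terms in Lemma 5.2, summed over interior slabs, are at most $\zeta/4$. This fixes $S$ and $C_\delta$. By (5.1), for any fixed $\tau$ and small $\epsilon$,
$$\sum_{k\text{ interior}}\epsilon\|w_x\|_*^2\ge\frac{\zeta}{4C_\delta}.$$
Choose $\delta'$ so that the sum of $\epsilon\delta'$ over interior slabs is at most half the right side. Take $\tau$ and $c'$ from Lemma 5.3. Then $\sum_kJ_k\ge c'\zeta/(8C_\delta)$. ∎

This completes the proof of Theorem 1.5.

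## 6. Independence from other noises and from partial environments

*Proof of Theorem 1.7.* For each $\epsilon$, the $\sigma$-fields $\mathcal O_k=\mathcal N_{k\epsilon,(k+1)\epsilon}$ form an observation with $\mathcal O=\mathcal N$. By stationarity and the independence of the slabs, its loss in direction $y$ is the quantity in the second alternative.

If this quantity does not tend to zero for some $y$, Theorem 1.5 gives $\operatorname{Var}\mathbb E[F|\mathcal N]=0$ for every $F$. This is the first alternative. The two alternatives clearly exclude each other.

In the self-similar case, the loss does not depend on $\epsilon$. In the second alternative it therefore vanishes for all $\epsilon$ and $y$. By stationarity, every $\mathcal L_{s,t}(x,y)$ is then $\mathcal N$-measurable. ∎

Corollary 1.8 follows by applying the theorem to the subnoise, or to each landscape as a companion of the other.

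*Proof of Theorem 1.9.* Take infinitely many copies of $\omega$ that are conditionally independent given $\theta$. Their rescaled passage times are jointly tight. Any subsequential limit $(\mathcal L^{(j)})_{j\ge1}$ is an exchangeable sequence of directed landscapes. It is jointly translation invariant, and it has independent increments because distinct rows of the lattice are independent.

The landscapes with $j\ge2$ generate a stationary companion noise $\mathcal N$ of $\mathcal L^{(1)}$. By de Finetti's theorem, for any square integrable function $X$ of a landscape,
$$\mathbb E\operatorname{Var}(X^{(1)}\mid\mathcal N)=\tfrac12\,\mathbb E(X^{(1)}-X^{(2)})^2 .$$
The variables $n^{-2/3}(G_n-4n)^2$ are uniformly integrable [LR10]. Let $v=\operatorname{Var}\mathcal L_{0,1}(0,0)$. If the limit is taken along $n_i$, and $m_i/n_i\to\epsilon>0$, it follows that
$$\epsilon^{-2/3}\,\mathbb E\operatorname{Var}\big(\mathcal L^{(1)}_{0,\epsilon}(0,0)\mid\mathcal N\big)=v\lim_i\vartheta_{m_i}.\tag{6.1}$$

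**Step 1. If $\liminf\vartheta_n>0$, the second alternative holds.** By (6.1) and Theorem 1.7, the landscapes $\mathcal L^{(1)}$ and $\mathcal L^{(2)}$ are independent in every subsequential limit. The variance of $\mathbb E[F(\mathcal L^n)\mid\theta]$ is the covariance of $F$ evaluated on the first two copies. It therefore tends to zero.

**Step 2. If $\limsup\vartheta_n>0$, then $\liminf\vartheta_n>0$.** Fix $0<\eta<\min(1/2,\limsup\vartheta_n)$. By Theorem 1.5, there is an integer $K\ge2$ such that every observation of mesh at most $1/K$, with loss at least $v\eta$ in direction $0$, satisfies
$$\operatorname{Var}\mathbb E[\mathcal L_{0,1}(0,0)|\mathcal O]\le v/4.$$

We claim that, for all large $m$,
$$\vartheta_m\ge\eta\quad\Longrightarrow\quad\vartheta_n\ge\eta\ \text{ for all }n\in[Km,K^2m].$$
Otherwise take a sequence of counterexamples $(m_i,n_i)$ with $m_i/n_i$ convergent, and pass to a limit along $n_i$. Applying (6.1) at the scale $\lim m_i/n_i$ and at scale $1$ gives $\lim\vartheta_{n_i}\ge3/4$, a contradiction.

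Start from one large $m$ with $\vartheta_m\ge\eta$. Iterating the claim gives $\vartheta_n\ge\eta$ for all $n\ge Km$.

**Step 3. Condition (1.1) implies $\vartheta_n\ge c$.** Order the sites of $\{0,\dots,n\}^2$, and let $\Delta_v$ be the martingale differences of $G_n$ as the pairs $(\omega_v,\theta_v)$ are revealed. Given the earlier pairs, $\Delta_v$ is a convex, nondecreasing, Lipschitz function of $\omega_v$.

The variables $\Delta_v-\mathbb E[\Delta_v|\theta]$ are again orthogonal. Conditioning on the earlier weights as well as on $\theta$ can only decrease the expected conditional variance. Hence
$$\mathbb E\operatorname{Var}(G_n|\theta)=\sum_v\mathbb E\operatorname{Var}(\Delta_v|\theta)\ge c\sum_v\mathbb E\Delta_v^2=c\operatorname{Var}G_n .$$
The three steps together prove the theorem. ∎

*Proof of Corollary 1.10.* We verify (1.1). Let $\phi'$ be the right derivative of $\phi$, which is nonnegative and nondecreasing. Given $\theta_0=j$, the density of $\omega_0$ on $[j\kappa,(j+1)\kappa)$ is bounded below independently of $j$. Therefore
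$$\operatorname{Var}(\phi(\omega_0)\mid\theta_0=j)\ge c_\kappa\,\phi'\big((j+\tfrac12)\kappa\big)^2 .$$
The Poincaré inequality for the exponential law, together with $\mathbb P(\theta_0=j)=e^\kappa\,\mathbb P(\theta_0=j+1)$, gives
$$\operatorname{Var}\phi(\omega_0)\le4\,\mathbb E\phi'(\omega_0)^2\le4e^\kappa\sum_{j\ge0}\mathbb P(\theta_0=j)\,\phi'\big((j+\tfrac12)\kappa\big)^2 .$$
This proves (1.1), so the second alternative of Theorem 1.9 holds.

The rounded weights are geometric. Their passage times, suitably centered and scaled, converge to the directed landscape [DV21]. These passage times are functions of $\theta$, so the two limits are independent. ∎

## References

[AHT26] D. Ahlberg, M. Hillairet, E. Toropova. Noise sensitivity in last-passage percolation. arXiv:2601.05361.

[BG91] M. Bramson, D. Griffeath. Capture problems for coupled random walks. In *Random Walks, Brownian Motion, and Interacting Particle Systems*, Birkhäuser, 1991.

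[Bha26] M. Bhatia. A non-trivial dynamics on the directed landscape. arXiv:2609.35124.

[BKS99] I. Benjamini, G. Kalai, O. Schramm. Noise sensitivity of Boolean functions and applications to percolation. *Publ. Math. IHÉS* 90 (1999).

[BS97] R. Bañuelos, R. G. Smits. Brownian motion in cones. *Probab. Theory Related Fields* 108 (1997).

[CH14] I. Corwin, A. Hammond. Brownian Gibbs property for Airy line ensembles. *Invent. Math.* 195 (2014).

[Cha14] S. Chatterjee. *Superconcentration and Related Topics.* Springer, 2014.

[CS14] I. Corwin, X. Sun. Ergodicity of the Airy line ensemble. *Electron. Commun. Probab.* 19 (2014).

[Dau24] D. Dauvergne. Wiener densities for the Airy line ensemble. *Proc. Lond. Math. Soc.* 129 (2024).

[DOV22] D. Dauvergne, J. Ortmann, B. Virág. The directed landscape. *Acta Math.* 229 (2022).

[DSV22] D. Dauvergne, S. Sarkar, B. Virág. Three-halves variation of geodesics in the directed landscape. *Ann. Probab.* 50 (2022).

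[DV21] D. Dauvergne, B. Virág. The scaling limit of the longest increasing subsequence. arXiv:2104.08210.

[GGH26] S. Ganguly, V. Ginsburg, Z. Himwich. Temperature chaos in directed polymers. arXiv:2607.18194.

[GH20] S. Ganguly, A. Hammond. Stability and chaos in dynamical last passage percolation. arXiv:2010.05837.

[GPS10] C. Garban, G. Pete, O. Schramm. The Fourier spectrum of critical percolation. *Acta Math.* 205 (2010).

[HP24] Z. Himwich, S. Parekh. The directed landscape is a black noise. arXiv:2404.16801.

[LR10] M. Ledoux, B. Rider. Small deviations for beta ensembles. *Electron. J. Probab.* 15 (2010).

[Rud79] D. J. Rudolph. An example of a measure preserving map with minimal self-joinings, and applications. *J. Analyse Math.* 35 (1979).

[Spi58] F. Spitzer. Some theorems concerning 2-dimensional Brownian motion. *Trans. Amer. Math. Soc.* 87 (1958).

[Tsi04] B. Tsirelson. Nonclassical stochastic flows and continuous products. *Probab. Surv.* 1 (2004).

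[TV98] B. Tsirelson, A. Vershik. Examples of nonlinear continuous tensor products of measure spaces and non-Fock factorizations. *Rev. Math. Phys.* 10 (1998).

[TW94] C. A. Tracy, H. Widom. Level-spacing distributions and the Airy kernel. *Comm. Math. Phys.* 159 (1994).
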